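\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }

\title{Growth of periodic points for dissipative H\'enon maps}
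\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every real H\'enon map which does not preserve area, the exponential growth rate of the number of periodic points equals the topological entropy. All periodic points are counted, hyperbolic or not. The main step is that a small Bowen ball of the complexified map contains subexponentially many periodic points. A larger cluster would produce a complex curve of almost periodic points with positive entropy. We exclude it by cutting orbits into segments which are trapped, in the sense of Yomdin theory, by their future or by their past.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result on the growth of periodic points}
A \emph{H\'enon map} is a polynomial automorphism $f$ of $\C^2$ which is polynomially conjugate to a finite composition of maps
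\begin{equation}\label{eq:henon}
(x,y)\mapsto (P(x)-ay,\;x),\qquad \deg P\geq2,\quad a\neq0 .
\end{equation}
By Friedland and Milnor \cite{FM}, every other polynomial automorphism of the plane is conjugate to a triangular map. The Jacobian of $f$ is a constant, denoted by $b$. If $f$ has real coefficients, we write $f_\R$ for its restriction to $\R^2$. The bounded orbits of $f_\R$ form a compact set, and $h_{top}(f_\R)$ denotes the topological entropy on this set.

Let $d$ be the degree of the composition. Katok's theorem \cite{Kat} and B\'ezout's theorem give, as observed in \cite{FM},
\[
h_{top}(f_\R)\;\leq\;\limsup_{n\to+\infty}\frac1n\log^+\#\Fix(f_\R^n)\;\leq\;\log d .
\]
Is the first inequality an equality? Bowen \cite{Bo} asked this for generic diffeomorphisms, and the answer is negative \cite{Kal}. For H\'enon maps the equality underlies the numerical evaluation of entropy by counting periodic orbits, as in \cite{BW}. To our knowledge it had been proved only for special parameters. We prove it for all maps which do not preserve area.

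\begin{mainthm}\label{thm:A}
Let $f$ be a real H\'enon map with $|b|\neq1$. Then
\[
\limsup_{n\to+\infty}\frac1n\log^+\#\Fix(f_\R^n)=h_{top}(f_\R).
\]
\end{mainthm}

Equivalently, the Artin--Mazur zeta function of $f_\R$ has radius of convergence $e^{-h_{top}(f_\R)}$. The theorem applies in particular to $(x,y)\mapsto(1-ax^2+y,\,bx)$ for all $a\neq0$ and $0<|b|<1$. We do not settle the case $|b|=1$.

\subsection{Clusters of complex periodic points}
Theorem~\ref{thm:A} follows from a local statement in $\C^2$. Let $B(x,n,\eps)$ be the set of $z\in\C^2$ such that $|f^k(z)-f^k(x)|<\eps$ for $0\leq k<n$.

\begin{mainthm}\label{thm:B}
Let $f$ be a H\'enon map of $\C^2$ with $|b|\neq1$. For every $\delta>0$ there is $\eps>0$ such that, for all large $n$ and all $x\in\C^2$, the ball $B(x,n,\eps)$ contains at most $e^{\delta n}$ fixed points of $f^n$, counted with multiplicity.
\end{mainthm}

In the language of Burguet \cite{Bu2}, $f$ is asymptotically per-expansive. In particular, the multiplicity of a fixed point of $f^n$ is $e^{o(n)}$, uniformly in the point. This can be seen as a weak substitute for the Fatou--Shishikura inequality of one-dimensional dynamics.

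\subsection{Distribution of real periodic points}
Theorem~\ref{thm:B} also describes where most real periodic points lie.

\begin{maincor}
Let $f$ be a real H\'enon map with $|b|\neq1$ and $h_{top}(f_\R)>0$. Along any sequence of periods realizing the limit in Theorem~\ref{thm:A}, every accumulation point of the uniform probabilities on $\Fix(f_\R^n)$ is a measure of maximal entropy of $f_\R$.
\end{maincor}

\subsection{New difficulties for non-hyperbolic periodic points}
Three facts prevent the usual methods from applying.

\head{No local argument is possible.}
Smooth and even real analytic surface diffeomorphisms can have arbitrarily many isolated periodic points in one Bowen ball \cite{Kal,As}. A proof has to use the global holomorphic extension of $f$.

\head{B\'ezout's theorem does not localize.}
There are $d^n$ complex fixed points of $f^n$, and most of them are saddles \cite{BLS2}. This leaves room for $e^{cn}$ points in one Bowen ball, which would dominate the real count when $c>h_{top}(f_\R)$.

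\head{There are no critical points.}
In dimension one, neutral cycles are controlled by finitely many critical orbits. No such finite set is available for H\'enon maps.

\subsection{A heuristic overview of the proof}
The idea of trapping a curve comes from Ghezal's work on surface endomorphisms \cite{Gh}. He bounds the entropy of a curve by cutting orbits into segments of a few types. On the main segments the curve is trapped, so that its Yomdin reparametrizations do not multiply. He then uses this once forward and once backward in time. Our proof also has decomposition types, trapped segments and two directions of time, but none of his theorems is used. Here the trap is not a rectangle given by Pesin theory. It is the set of points which follow an adjacent piece of orbit.

Assume that $|b|<1$ and that a tiny Bowen ball contains $e^{cn}$ fixed points of $f^n$.

\head{Part 1: A cluster produces entropy on a complex curve.}
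The map $f^n-\mathrm{id}$ is extremely small along a complex curve through the cluster. We run a Brownian motion on this curve until $f^n-\mathrm{id}$ becomes merely exponentially small. The final point is an almost periodic orbit, and its law has entropy at least $cn$. We cut the Brownian path into short stages and ask which parts of the orbit receive new entropy during each stage.

\head{Part 2: Most segments are trapped by their future.}
The tangent vector to the curve is periodic under $Df$. The orbit can only move at positions where this vector is close to its largest size. After these positions comes a frozen segment which strongly expands the transverse direction. Reading the orbit backward from there, we find that new entropy appears only on \emph{falling segments}, where the tangent vector is contracted faster than area.

\head{Part 3: Falling segments are trapped by their past.}
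Since $f$ contracts area, a falling segment is determined by a short piece of orbit just before it. So the entropy $cn$ is written twice, at nearby positions. This holds at arbitrarily small scales, if the stages are short enough. But the orbit is a bounded martingale, so its whole history has entropy $O(n)$, and such a redundancy can occur at only boundedly many scales.

The last pigeonhole is similar to Tao's entropy decrement argument \cite{Tao}. The fact that a segment creates no entropy when the derivative sets no new record is also behind the neutral blocks of Buzzi, Crovisier and Sarig \cite{BCS}.

\subsection{Comments and questions}
When $|b|=1$, the piece of orbit which traps a falling segment may be long, and Part 3 breaks down.

\begin{question}
Do Theorems~\ref{thm:A} and~\ref{thm:B} hold when $|b|=1$?
\end{question}

Our argument gives no explicit rate.

\begin{question}
Is the multiplicity of a fixed point of $f^n$ bounded by a polynomial in $n$?
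\end{question}

\subsection{Previous results}
The equality of Theorem~\ref{thm:A} is classical for uniformly hyperbolic maps \cite{Bo}. For H\'enon maps it is also known when $h_{top}(f_\R)=\log d$, in which case all periodic points are real \cite{BLS1}, and for the strongly dissipative parameters studied by Wang and Young \cite{WY}.

For every $C^\infty$ surface diffeomorphism, Burguet \cite{Bu2} proved the equality for the periodic points whose Lyapunov exponents stay away from zero. The reduction to a count in one Bowen ball is his. Sharper asymptotics were recently obtained by Liao and Tong \cite{LT1,LT2}, and a version in higher dimension appears in \cite{chi}. These results for smooth maps cannot count all periodic points, because super-exponential growth is locally generic \cite{Kal}, even in families \cite{Be}. The new point here is the control of the points with a multiplier close to $1$.

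\subsection{Outline of the paper}
Section~\ref{sec:yomdin} contains the estimates from Yomdin theory. Section~\ref{sec:curves} constructs the Brownian motion on curves of almost periodic points. Section~\ref{sec:main} contains the entropy argument, and Section~\ref{sec:proofs} deduces the main theorems.

\head{Conventions.}
In Sections~\ref{sec:yomdin} to~\ref{sec:main}, $f$ is a composition of maps \eqref{eq:henon} with $|b|<1$, the integer $n$ is large, and
\[
\beta=-\log|b|>0,\qquad \Phi=f^n-\mathrm{id}.
\]
The symbols $o(\cdot)$ and $O(\cdot)$ refer to $n\to+\infty$. They may depend on $f$ and on constants chosen independently of $n$, and they are uniform in everything else. Intervals are intervals of integers unless stated otherwise, and their elements are called \emph{positions}. Shannon entropy is denoted by $H$.

\section{Yomdin theory and trapped orbit segments}\label{sec:yomdin}

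\subsection{Preliminaries}

\begin{lemma}\label{lem:ball}
There is a closed ball $\B\subset\C^2$, centered at $0$ and independent of $n$, with the following property. If $|\Phi(z)|\leq1$, then $z,\dots,f^n(z)$ belong to $\B$ and are at distance at least $1$ from its boundary.
\end{lemma}

\begin{proof}
The parts of highest degree of $f$ and $f^{-1}$ are nonzero multiples of $(x^d,0)$ and $(0,y^d)$, with $d\geq2$. Hence $\max(|f(z')|,|f^{-1}(z'')|)/|z'|\to+\infty$ when $|z'|\to+\infty$ and $|z'-z''|\leq1$. Let $f^k(z)$ have the largest norm in the segment. Apply this with $z'=z''=f^k(z)$ if $0<k<n$, and with $(z',z'')=(z,f^n(z))$ otherwise.
\end{proof}

Thus $\Fix(f^n)$ is a compact analytic set, hence finite. Let $\Lambda\geq2$ bound the first and second derivatives of $f^{\pm1}$ on $2\B$, and set
\[
\lambda=\log\Lambda,\qquad d_0=\operatorname{diam}\B,\qquad \rho=\Lambda^{-100n}.
\]
Along orbits in $2\B$ we have $\|Df^k\|\leq\Lambda^{|k|}$ and $\|D^2f^k\|\leq\Lambda^{3|k|}$. For an interval $I\subset[-n,2n]$, let
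\[
\B_I=\{z:\ f^k(z)\in\B\text{ for all }k\in I\},\qquad d_I(z,z')=\max_{k\in I}|f^k(z)-f^k(z')|.
\]

\subsection{Reparametrizations}
Let $Q=(0,1)^4$ and $\|\tau\|_r=\max_{1\leq j\leq r}\sup\|D^j\tau\|$. We use the algebraic lemma of Yomdin and Gromov \cite{Yo,Gr}, of which complete proofs are in \cite{Bu1,BN}.

\begin{thm}\label{thm:alg}
Given $r,l\geq1$, there is $C$ such that, for every polynomial map $P:\R^4\to\R^l$ of degree at most $r$, the set $\{t\in Q:|P(t)|\leq1\}$ is the union of the images of at most $C$ maps $\psi:Q\to Q$ of class $C^r$ with $\|\psi\|_r\leq1$ and $\|P\circ\psi\|_r\leq1$.
\end{thm}

A \emph{reparametrization} is a $C^r$ map $\psi:Q\to Q$ such that $\|D\psi\|\leq1$ and $\|\chi\circ\psi\|_r\leq\|\chi\|_r$ for every $C^r$ map $\chi$. To \emph{subdivide} a map defined on $Q$ is to compose it with the homotheties onto a family of subcubes covering $Q$. A map $\psi$ with $\|\psi\|_r\leq1$ can be subdivided into a number of reparametrizations depending only on $r$.

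\begin{lemma}\label{lem:step}
For $r\geq2$ there is $\Upsilon=\Upsilon(r)\geq1$ with the following property. Let $\tau:Q\to\R^4$ satisfy $\|D^r\tau\|\leq L\eps$, with $L\geq1$. Let $\Theta\subset Q$ satisfy one of the conditions:
\begin{enumerate}[label=(\roman*)]
\item $\tau(\Theta)$ lies in a ball of radius $\eps$;
\item $\|D\tau\|\leq\eps$ on $\Theta$.
\end{enumerate}
Then $\Theta$ is covered by the images of at most $\Upsilon L^{4/r}$ reparametrizations $\psi$ with $\|\tau\circ\psi\|_r\leq\eps$.
\end{lemma}

\begin{proof}
Below, $C$ denotes constants depending only on $r$. After subdividing into $CL^{4/r}$ cubes we may assume $L=1$. A Taylor polynomial $P$ of degree $r-1$ is then $C\eps$-close to $\tau$ in the $C^r$ topology.

In case (i), let $y$ be the center of the ball and apply Theorem~\ref{thm:alg} to $(P-y)/(C\eps)$. This covers $\Theta$ by maps $\psi$ with $\|\tau\circ\psi\|_r\leq C\eps$, and a bounded subdivision concludes.

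In case (ii), apply Theorem~\ref{thm:alg} to $DP/(C\eps)$. On the image of each resulting $\psi$ we have $\|D\tau\|\leq C\eps$, so $\tau\circ\psi$ is $C\eps$-Lipschitz. Hence $\tau(\Theta)$ is covered by $C$ balls of radius $\eps$, and we are back to case (i).
\end{proof}

\subsection{Trapped segments}
A \emph{tangent orbit} at $z$ is a sequence $w_k=Df^k(z)w$.

\begin{defn}
Let $I\subset I'$ be nonempty intervals and $\xi\geq0$. We say that $I'$ is \emph{$\xi$-trapped by $I$} at $z$ if every tangent orbit at $z$ with $|w_k|\leq1$ on $I$ satisfies $|w_k|\leq e^\xi$ on $I'$.
\end{defn}

Parts (b) and (c) below are standard consequences of Yomdin theory; compare \cite{Yo,Bz}.

\begin{prop}\label{prop:yomdin}
Let $I\subset I'\subset[-n,2n]$ be nonempty intervals.
\begin{enumerate}[label=(\alph*)]
\item Let $E\subset\B_{I'}$ have $d_I$-diameter at most $10/n$. If $I'$ is $\xi$-trapped by $I$ at every point of $E$, then $E$ is covered by $e^{4\xi+o(n)}$ sets of $d_{I'}$-diameter less than $1/n$.
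\item There is a function $\omega$, with $\omega(\eps)\to0$ as $\eps\to0$, such that for every $y\in\B_I$ the set
\[
\Big\{z\in\B_I:\ \sum_{k\in I}|f^k(z)-f^k(y)|^2\leq4\eps|I|\Big\}
\]
is covered by $e^{\omega(\eps)|I|+o(n)}$ sets of $d_I$-diameter less than $1/n$.
\item If $E\subset\{|\Phi|\leq2\rho\}$ is a Borel set of $d_{[0,n)}$-diameter at most $10/n$, then $\int_E|\det D\Phi|^2\leq e^{o(n)}\rho^4$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix integers $r,\ell$ and let $\kappa=\frac1\ell\log\big(\Upsilon(2\Lambda^\ell)^{4/r}\big)$. Taking $r$ large and then $\ell$ large makes $\kappa$ arbitrarily small. A \emph{chart} is a $C^r$ map $\sigma:Q\to\C^2$. Suppose that $\|f^j\circ\sigma\|_r\leq\eps$, and that $\sigma(Q)$ contains a point whose orbit stays in $\B$ between the positions $j$ and $j\pm\ell$. If $\eps$ is small in terms of $r$ and $\ell$, the chain rule gives $\|D^r(f^{j\pm\ell}\circ\sigma)\|\leq2\Lambda^\ell\eps$, since all terms but one are of order $\eps^2$.

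Call \emph{control positions} those congruent to $\min I$ modulo $\ell$. Let $E\subset\B_I$ be such that each $f^k(E)$, $k\in I$, lies in a ball of radius $\eps$. Start with boundedly many charts $\sigma$ covering $E$ such that $f^{\min I}\circ\sigma$ is affine with derivative at most $\eps$. Apply Lemma~\ref{lem:step}(i) at the successive control positions, discarding the charts which miss $E$. Reparametrizations preserve the bounds already obtained. We thus cover $E$ by $O(e^{\kappa|I|})$ charts such that
\begin{equation}\label{eq:charts}
\|f^j\circ\sigma\|_r\leq\eps\ \text{ at control positions }j\in I,\qquad \|D(f^k\circ\sigma)\|\leq\Lambda^\ell\eps\ \text{ for }k\in I .
\end{equation}

(a) Take $\eps=10/n$. Subdivide each chart into $O(e^{4\xi})$ pieces so that $\|D(f^k\circ\sigma)\|\leq e^{-\xi}\eps$ for $k\in I$. By the trapping hypothesis, $\|D(f^k\circ\sigma)\|\leq\eps$ on $\sigma^{-1}(E)$ for all $k\in I'$, and this persists under reparametrization. We can therefore continue the induction on both sides of $I$, using Lemma~\ref{lem:step}(ii). We obtain $O(e^{4\xi+\kappa|I'|})$ charts satisfying \eqref{eq:charts} on $I'$. A bounded subdivision gives the required diameter, and $\kappa$ is arbitrary.

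(b) Let $\eps'=\eps^{1/3}$. A point $z$ of the set satisfies $|f^k(z)-f^k(y)|\leq\eps'$ except at $4\eps'|I|$ positions at most. Specify these positions and, for each of them, a ball of radius $\eps'$ containing $f^k(z)$. The number of choices is at most $e^{\omega_1(\eps)|I|}$, where $\omega_1(\eps)\to0$. For each choice use \eqref{eq:charts} at scale $\eps'$, with $\kappa$ as small as $\eps'$ allows, and subdivide into $O(n^4)$ pieces.

(c) Use \eqref{eq:charts} with $I=[0,n)$ and $\eps=10/n$. Then $\|\Phi\circ\sigma\|_r\leq1$ for large $n$. Subdivide into $O(\rho^{-24/r})$ cubes of side $\rho^{6/r}$. On each piece, $\Phi\circ\sigma$ is $O(\rho^6)$-close in the $C^1$ topology to a polynomial $P$ of degree less than $r$. The real Jacobian of $\Phi$ is $|\det D\Phi|^2$. So the piece contributes at most
\[
\int_{\{|P|\leq3\rho\}}|\det DP|+O(\rho^6)=O(\rho^4),
\]
by the area formula and B\'ezout's theorem. The total is $O(e^{\kappa n}\Lambda^{2400n/r}\rho^4)$, where $r$ is arbitrarily large and $\kappa$ is arbitrarily small.
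\end{proof}

\subsection{Entropy of a random orbit}
For each $I$, fix a maximal $\frac1n$-separated subset of $(\B_I,d_I)$. Let $[z]_I$ be a point of this subset within $1/n$ of $z$, chosen measurably, and write $[z]=[z]_{[0,n)}$. By Proposition~\ref{prop:yomdin}(a) with $I'=I$, the map $z\mapsto[z]_I$ takes $e^{o(n)}$ values on any set of $d_I$-diameter $1/n$.

Let $y,z$ be random points of $\B_{[-n,2n]}$. A random variable $\mathcal Z$ \emph{locates $z$ on $I$} if it determines each $f^k(z)$, $k\in I$, up to an error $4/n$. Proposition~\ref{prop:yomdin} gives the following rules.
\begin{enumerate}[label=(E\arabic*)]
\item If $\mathcal Z$ locates $z$ on $I$ and $I'$ is almost surely $\xi$-trapped by $I$ at $z$, then $H([z]_{I'}\mid\mathcal Z)\leq4\xi+o(n)$. This includes the case $I'=I$, $\xi=0$.
\item Let $k=\min I$. If almost surely $\|Df^{j-k}(f^kz)\|\leq e^\xi$ for all $j\in I$, then $[z]_I$ takes at most $e^{4\xi+o(n)}$ values. One can always take $\xi=\lambda|I|$.
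\item If almost surely $\sum_{k\in I}|f^k(z)-f^k(y)|^2\leq\eps|I|$, then $H([z]_I\mid[y]_I)\leq\omega(\eps)|I|+o(n)$.
\end{enumerate}
For (E2), cover $\B$ by $O(n^4)$ balls of radius $1/n$ and note that $I$ is $\xi$-trapped by $\{k\}$.

\section{Curves of almost periodic points}\label{sec:curves}

\subsection{The neutral direction}
If $|\Phi(z)|\leq2\rho$, then $z\in\B_{[-n,2n]}$ and $|f^{k+n}(z)-f^k(z)|\leq2\Lambda^n\rho$ for $|k|\leq n$. So shifting positions by $n$ moves the orbit by $o(1/n)$, and multiplies the norms $\|Df^j(f^kz)\|$, $0\leq j\leq n$, by $1+o(1)$. Let
\[
W=\{z:\ |\Phi(z)|\leq2\rho,\ |\det D\Phi(z)|\leq\rho^{1/3}\}.
\]

\begin{lemma}\label{lem:tiny}
A connected component of $\{|\Phi|\leq2\rho\}$ is contained in $W$ or has diameter at most $2\rho^{1/2}$.
\end{lemma}

\begin{proof}
Suppose that it contains $z\notin W$. Then $\|D\Phi(z)^{-1}\|\leq2\Lambda^n\rho^{-1/3}$. On the sphere of center $z$ and radius $\rho^{1/2}$, Taylor's formula gives $|\Phi|\geq\frac12\Lambda^{-n}\rho^{5/6}-\Lambda^{3n}\rho-2\rho>2\rho$.
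\end{proof}

A fixed point of $f^n$ is \emph{degenerate} if its component is contained in $W$. Define
\[
\Pi=Df^n-b^n\mathrm{Id},\qquad A_k=\log\|Df^k\cdot\Pi\|,\qquad S=\max_{0\leq k<n}A_k,\qquad Y_k=S-A_k .
\]
The functions $A_k$ and $S$ are plurisubharmonic on $\C^2$.

\begin{lemma}\label{lem:neutral}
Let $z\in W$. Then $-2\leq S\leq2\lambda n+1$ and $|A_{k+1}-A_k|\leq\lambda$. Moreover:
\begin{enumerate}[label=(N\arabic*)]
\item there is a tangent orbit $(v_k)$ with $\log|v_k|=A_k+o(1)$ on $[-n,2n]$, and $A_{k+n}=A_k+o(1)$ for $|k|\leq n$;
\item for every $u\in\C^2$ and $0\leq k<n$,
\[
|Df^ku|\leq O(1)\Big(e^{-Y_k}\max_{0\leq j<n}|Df^ju|+\Lambda^n|D\Phi\,u|\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=Df^n(z)$ and $\gamma=\det D\Phi(z)=1-\operatorname{tr}T+b^n$. Then
\[
\operatorname{tr}\Pi=1-b^n-\gamma,\qquad\det\Pi=b^n\gamma,\qquad(T-\mathrm{Id})\Pi=-\gamma T,
\]
the last identity being the Cayley--Hamilton theorem. So $\frac13\leq\|\Pi\|\leq2\Lambda^n$, and the first assertions follow.

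Let $v$ be the image under $\Pi$ of a unit vector realizing its norm. Then $\Pi$ differs by at most $3\rho^{1/3}$ from a matrix of rank one, norm $|v|$ and image $\C v$. Also $|Tv-v|\leq\Lambda^n\rho^{1/3}$. Since $|v_k|\geq\frac13\Lambda^{-|k|}$ and $\rho^{1/3}<\Lambda^{-33n}$, this gives (N1).

Finally $(1-b^n)u=\Pi u-D\Phi\,u$. Hence there is $\alpha\in\C$ such that
\[
|Df^ku-\alpha v_k|\leq2\Lambda^n\big(|D\Phi\,u|+3\rho^{1/3}|u|\big)\qquad(0\leq k<n).
\]
Bound $|\alpha|$ using a position where $A_k=S$. The term containing $\rho^{1/3}$ is absorbed because $e^{-Y_k}\geq\Lambda^{-n}$. This gives (N2).
\end{proof}

For a tangent orbit $(w_k)$, let $w_k^\perp$ be the component of $w_k$ orthogonal to $v_k$. Since $\det Df=b$,
\begin{equation}\label{eq:wronskian}
|w_k^\perp|\,|v_k|=|b|^{k-j}\,|w_j^\perp|\,|v_j| .
\end{equation}
In orthonormal bases with first vector $v_k/|v_k|$, the differential from position $j$ to position $k$ is upper triangular. Its diagonal entries have moduli
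\begin{equation}\label{eq:diag}
|v_k|/|v_j|\qquad\text{and}\qquad|b|^{k-j}|v_j|/|v_k| .
\end{equation}
In a product of such matrices, the corner entry is a sum with one term for each factor. This term is the corner of the factor, multiplied by the first diagonal entries of the later factors and by the second diagonal entries of the earlier ones.

\subsection{Sweeping a cluster}
We use the classical relations between Brownian motion, holomorphic functions and martingales; see \cite{RY}.

\begin{prop}\label{prop:sweep}
Let $F$ be a nonempty set of fixed points of $f^n$, of total multiplicity $N$. There is a random continuous path $(z_t)_{t\geq0}$ in $\{|\Phi|\leq2\rho\}$, starting in $F$ and stopped at a finite time at a point $z_\infty$, with the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item There is a process $u_t\in\C^2$ such that, for every polynomial map $G$, the process $G(z_t)$ is a bounded martingale with quadratic variation $\int|DG(z_t)u_t|^2dt$.
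\item If $\varphi$ is plurisubharmonic, and finite and continuous near the components of $\{|\Phi|\leq2\rho\}$ meeting $F$, then $\varphi(z_t)$ is a submartingale.
\item $\Prob(z_\infty\in E)\leq e^{o(n)}/N$ for every Borel set $E$ of $d_{[0,n)}$-diameter at most $10/n$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose independently and uniformly a complex line $L\subset\C^2$ through $0$ and a radius $\rho'\in[\rho,2\rho]$. By Bertini's theorem, the algebraic curve $\Phi^{-1}(L)$ is almost surely reduced. On its normalization, $\Phi$ induces a holomorphic function $h$ with values in $L\simeq\C$. The multiplicity of a fixed point of $f^n$ is the sum of the orders of $h$ at the points above it. By Lemma~\ref{lem:ball}, $\Omega=\{|h|<\rho'\}$ is relatively compact, and $h$ is a proper map from $\Omega$ to a disc.

Choose a point above $F$ with probability (order of $h$)$/N$. Run from it a Brownian motion for some conformal metric, until it reaches $\partial\Omega$, and let $z_t$ be its image in $\C^2$. Properties (S1) and (S2) are classical.

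The sum of a harmonic function over the fibers of $h$ is harmonic on the disc. So the sum of the harmonic measures of all the zeros of $h$, with multiplicity, is the pull-back by $h$ of the uniform probability on the circle of radius $\rho'$. The law of a uniform point of this random circle has density $O(\rho^{-4})$ in $\C^2$. By the area formula,
\[
\Prob(z_\infty\in E)\leq\frac{O(\rho^{-4})}N\int_{E\cap\{|\Phi|\leq2\rho\}}|\det D\Phi|^2 ,
\]
and (S3) follows from Proposition~\ref{prop:yomdin}(c).
\end{proof}

\begin{lemma}\label{lem:frozen}
Suppose that all points of $F$ are degenerate. With probability $1-o(1)$, the following holds for all $0\leq k<n$. On any interval of time during which $Y_k(z_t)>\sqrt n$, the point $f^k(z_t)$ moves by at most $1/n$.
\end{lemma}

\begin{proof}
The path stays in $W$. The expected total quadratic variation is at most $d_0^2$ for each $f^j(z_t)$, and at most $4\rho^2$ for $\Phi(z_t)$. By (S1) and (N2), the martingale $\int\mathbf 1_{\{Y_k>\sqrt n\}}\,df^k(z_t)$ has expected quadratic variation $O(ne^{-2\sqrt n}+\Lambda^{2n}\rho^2)$. By Doob's inequality, its norm stays below $1/(2n)$ for all $k$, with probability $1-o(1)$.
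\end{proof}

\subsection{Blocks on which a profile is almost affine}
A \emph{scale} is a number $m=2^{-j}$. An \emph{$m$-block} is an interval $\{k:\ im\leq k/n<(i+1)m\}$ contained in $[0,n)$. Let $A$ be a $\lambda$-Lipschitz function on $\{0,\dots,n\}$ and let $B=[k,k_+)$ be a block. We denote by $\Delta_B$ the uniform distance on $[k,k_+]$ from $A$ to the affine functions, and by $\sigma_B$ the slope of a closest one.

\begin{lemma}\label{lem:affine}
Given $\gamma,M_0>0$ and a scale $m^+$, there is a scale $m^-<m^+$ such that the following holds for large $n$. For every random finite family of $\lambda$-Lipschitz functions with expected cardinality at most $M_0$, there is a scale $m\in[m^-,m^+]$ such that the sum of $\Delta_B$ over the family and over all $m$-blocks has expectation at most $\gamma n$.
\end{lemma}

\begin{proof}
Interpolate $A$ linearly on the real interval $[0,n]$. Let $A'_j$ be the conditional expectation of $A'$ on the real dyadic intervals of length $2^{-j}n$, for the normalized Lebesgue measure. Comparing $A$ with its chords gives, for any integer $l\geq1$,
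\[
\sum_{2^{-j}\text{-blocks }B}\Delta_B\leq n\big(\|A'_{j+l}-A'_j\|_{L^2}+2\lambda2^{-l}\big)+O(1).
\]
Let $j$ take $q$ values in arithmetic progression of step $l$, starting with $2^{-j}=m^+$. The differences $A'_{j+l}-A'_j$ are orthogonal, so their norms have sum at most $\lambda\sqrt q$. Hence, for one of these $j$, the expectation is at most $nM_0\lambda(q^{-1/2}+2^{1-l})+O(1)$. Take $q$ and $l$ large.
\end{proof}

\section{Clusters of periodic points have subexponential size}\label{sec:main}

\subsection{Statement of the main Proposition}

\begin{prop}\label{prop:main}
A set of $d_{[0,n)}$-diameter at most $1/n$ contains at most $e^{o(n)}$ fixed points of $f^n$, counted with multiplicity.
\end{prop}

\subsection{Proof of Proposition \ref{prop:main}}
Apply Proposition~\ref{prop:sweep} to the non-degenerate fixed points in such a set. By Lemma~\ref{lem:tiny}, the point $z_\infty$ stays in a set of $d_{[0,n)}$-diameter $10/n$. So their total multiplicity is $e^{o(n)}$, by (S3).

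We now argue by contradiction. Assume that there is $c\in(0,1)$ such that, for infinitely many $n$, some set $F$ of degenerate fixed points has $d_{[0,n)}$-diameter at most $1/n$ and total multiplicity $N\geq e^{cn}$. Let $(z_t)$ be the path given by Proposition~\ref{prop:sweep}. It stays in $W$.

\head{Step 1. Choice of the constants.}
Let $C_1\geq1$ be the constant of Claim~\ref{claim:size} below, which depends only on $\lambda$ and $\beta$. Choose a scale $\eta$, and then $K$ and $\eps$, such that
\begin{equation}\label{eq:const1}
\lambda\eta\leq c/100,\qquad K=40\lambda/\eta,\qquad \omega(\eps)\,C_1(K+1)\leq c/100 .
\end{equation}
Let $C_2=(4\lambda+1)(1+d_0^2/\eps)$ and let $\nu_*$ be an integer with $C_2/\nu_*\leq c/100$.

We define scales $\eta=m_0>m_1>\dots>m_{\nu_*}$. Given $m_\nu$, choose successively $\zeta_\nu$, $\delta_\nu$ and a scale $m_\nu^+\leq\min(m_\nu,\zeta_\nu)$ such that, with $M_\nu=1+d_0^2/\delta_\nu$,
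\begin{equation}\label{eq:const2}
\frac{3C_1C_2\,\zeta_\nu}{m_\nu}\leq\frac c{100},\qquad \frac{K\omega(\delta_\nu)}{\zeta_\nu}\leq\frac c8,\qquad KM_\nu m_\nu^+\leq\frac c{16}.
\end{equation}
In particular $\zeta_\nu\leq c/200$. Let $m_{\nu+1}$ be the scale $m^-$ given by Lemma~\ref{lem:affine} for $\gamma=10^{-4}c$, $M_0=M_\nu$ and $m^+=m_\nu^+$. Finally, choose a scale $s$ with $20M_\nu s\leq m_{\nu_*}$ for all $\nu<\nu_*$.

None of these constants depends on $n$. The $\eta$-blocks are called \emph{windows} and the $s$-blocks are called \emph{cells}.

\head{Step 2. A range of scales with little redundancy.}
Let $R$ be a cell. Record $[z_t]_R$ at time $0$, and again whenever the vector $(f^k(z_t))_{k\in R}$ reaches squared distance $\eps|R|$ from its value at the previous record. Let $\cD_R$ be the list of these records.

Increments of a martingale between successive stopping times are orthogonal. So $\cD_R$ has expected length at most $1+d_0^2/\eps$, and (E2) gives $H(\cD_R)\leq C_2|R|$ for large $n$. For a block $B$, let $\cD_B=(\cD_R)_{R\subset B}$. For a scale $m\geq s$, let
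\[
e(m)=\sum_{m\text{-blocks }B}H(\cD_B).
\]
This is a non-increasing function of $m$ with values in $[0,C_2n]$. Hence there is $\nu<\nu_*$ such that
\begin{equation}\label{eq:stable}
e(m_{\nu+1})-e(m_\nu)\leq cn/100 .
\end{equation}
We fix this $\nu$ and write $\zeta=\zeta_\nu$ and $\delta=\delta_\nu$.

\head{Step 3. Stages and marked positions.}
Let $\tau_0=0$. Let $\tau_i$ be the first time $t>\tau_{i-1}$ at which
\[
\sum_{0\leq k<n}|f^k(z_t)-f^k(z_{\tau_{i-1}})|^2=\delta n,
\]
or the final time if there is none. The interval of time $[\tau_{i-1},\tau_i]$ is the \emph{stage} $i$. Let $M$ be the number of stages and $z^i=z_{\tau_i}$, so that $z^M=z_\infty$. As in Step 2, $\E M\leq M_\nu$.

Apply Lemma~\ref{lem:affine} to the functions $k\mapsto A_k(z^i)$, $1\leq i\leq M$. It gives a scale $m\in[m_{\nu+1},m_\nu^+]$. From now on, \emph{block} means $m$-block. Writing $\Delta^i$ for the sum of $\Delta_B$ over the blocks for $z^i$, we have $\E\sum_i\Delta^i\leq10^{-4}cn$.

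Let $A_B=\max_{k\in B}A_k$. A block $B$ is \emph{active} at time $t$ if $A_B(z_t)\geq S(z_t)-\sqrt n$. In each window, the rightmost block which is active at some time of stage $i$, if there is one, is called \emph{marked} for this stage. Its first position is a \emph{marked position}. Every stage has at least one marked position. Let
\[
Z_i=\sum_{p\text{ marked for stage }i}Y_p(z^i).
\]

\begin{claim}\label{claim:Z}
We have $\E\sum_{i\leq M}Z_i\leq4\lambda n/\eta$.
\end{claim}

\begin{proof}
Fix a window. For $t$ in stage $i$, let $B(t)$ be its rightmost block which has been active during $[\tau_{i-1},t]$. Set $\phi_t=A_{B(t)}(z_t)$, or $\phi_t=S(z_t)$ as long as there is no such block.

The block $B(t)$ changes at most $1/m$ times, at stopping times. At each change $\phi$ drops by at most $\sqrt n$, since it passes from a value at most $S$ to a value at least $S-\sqrt n$. Between the changes it is a submartingale, by (S2). The event $\{i\leq M\}$ is known at time $\tau_{i-1}$. Therefore
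\[
\E\big[S(z^i)-\phi_{\tau_i};\ i\leq M\big]\leq\E\big[S(z^i)-S(z^{i-1});\ i\leq M\big]+\frac{\sqrt n}m\,\Prob(i\leq M).
\]
The sum over $i$ of the right-hand side is at most $2\lambda n+o(n)$, by Lemma~\ref{lem:neutral}. If the window has a marked position $p$, then $Y_p(z^i)\leq S(z^i)-\phi_{\tau_i}+\lambda mn$. Since $mM_\nu\leq1$ and there are $1/\eta$ windows, the claim follows.
\end{proof}

We call \emph{good} the event on which the conclusion of Lemma~\ref{lem:frozen} holds, all lists $\cD_R$ have length at most $n$, and
\begin{equation}\label{eq:good}
M\leq10M_\nu,\qquad\sum_i\Delta^i\leq10^{-3}cn,\qquad\sum_iZ_i\leq Kn .
\end{equation}
By Markov's inequality, its probability is at least $0.7-o(1)$.

\head{Step 4. Decomposition of orbits into segments.}
Fix a stage $i$. In this step all quantities are evaluated at $z^i$. Let $p_1<\dots<p_q$ be the marked positions, and extend them by $p_{a+q}=p_a+n$. Define
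\[
G_a=\max_{p_a\leq j\leq p_{a+1}}\|Df^{j-p_a}(f^{p_a}z^i)\|\quad(1\leq a\leq q),\qquad G_{a+q}=G_a .
\]
Let $\theta=cn/20$. We distinguish three classes of stages.
\begin{itemize}[label={--}]
\item \textbf{Wild stages:} $Z_i>\zeta n$.
\item \textbf{Tame stages:} $Z_i\leq\zeta n$, and there is $a$ such that $|b|^{p_{a'}-p_a}G_{a'}\leq e^\theta$ for all $a\leq a'<a+q$.
\item \textbf{Regular stages:} all the others.
\end{itemize}
In a stage which is not wild, (N1) gives
\begin{equation}\label{eq:nearmax}
|v_j|\leq2e^{\zeta n}|v_{p_a}|\qquad\text{for all }j\in[-n,2n]\text{ and }1\leq a\leq2q .
\end{equation}

Suppose that the stage is regular, and let $p$ be the marked position of a window. For $-n\leq k\leq p$, let $\bar A(k)=\max_{k\leq j\leq p}A_j$. This function is non-increasing, and its total variation is at most $Y_p+o(1)$. A block $B=[k,k_+)$ of the window, lying to the left of $p$, is called:
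\begin{itemize}[label={--}]
\item \textbf{rising} if $\sigma_B>0$;
\item \textbf{neutral} if $-\beta\leq\sigma_B\leq0$;
\item \textbf{falling} if $\sigma_B<-\beta$.
\end{itemize}
If $B$ is falling, its \emph{falling segment} $B'$ is the shortest initial interval of $B$ which is a union of cells and contains all $j\in B$ with $A_j>\bar A(k_+)$. It may be empty. If it is not, let $I_B=[j,k)$, where $j<k$ is the largest integer such that
\begin{equation}\label{eq:past}
\beta(k-j)-(A_j-A_k)\geq\lambda|B'| .
\end{equation}
Let $U_i$ be the union of the cells which meet one of the intervals $B'$ or $I_B$.

\begin{claim}\label{claim:size}
There is $C_1=C_1(\lambda,\beta)$ such that, in every regular stage, the intervals $I_B$ are well defined and
\[
|I_B|\leq2C_1\zeta n,\qquad|U_i|\leq C_1\big(Z_i+\Delta^i+sn/m\big)+O(1).
\]
\end{claim}

\begin{proof}
Let $B=[k,k_+)$ be falling, with $B'\neq\emptyset$. For $j\in B$ we have $A_j\leq A_k-\beta(j-k)+2\Delta_B$. Hence
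\[
\bar A(k)\leq A_k+2\Delta_B,\qquad|B'|\leq\beta^{-1}\big(\bar A(k)-\bar A(k_+)+2\Delta_B\big)+sn+O(1).
\]
The first inequality gives $Y_k\leq\zeta n+2\Delta_B$. So \eqref{eq:past} holds as soon as $\beta(k-j)\geq\lambda|B'|+\zeta n+2\Delta_B+1$. Since $\Delta_B\leq\lambda|B|$ and $m\leq\zeta$, this gives the bound on $|I_B|$. Note that $2C_1\zeta<1$ by \eqref{eq:const2}, so that $j\geq-n$.

Let now $I_B=[j,k)$. Inequality \eqref{eq:past} fails at $j+1$, so
\[
\beta|I_B|\leq\bar A(j)-\bar A(k)+\lambda|B'|+2\Delta_B+O(1).
\]
In each window, select a subfamily of the intervals $I_B$ with the same union, in which no position is covered three times. Summing the bounds for $|B'|$ and for these $|I_B|$, the variation of $\bar A$ is used a bounded number of times. Completing the intervals to unions of cells adds at most $sn+1$ positions per block. The bound on $|U_i|$ follows.
\end{proof}

On the good event, the choice of $s$ and \eqref{eq:good} give
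\begin{equation}\label{eq:U}
\sum_{i\text{ regular}}|U_i|\leq C_1(K+1)n .
\end{equation}

\head{Step 5. Decomposition types.}
On the good event, the \emph{type} of the path consists of $M$ and, for every stage $i$, of the following data:
\begin{itemize}[label={--}]
\item its class and its marked positions;
\item an index $a$ as in the definition if it is tame, and an index $a_*\in[q,2q)$ maximizing $G_a$ if it is regular;
\item the classes of the blocks, the integers $\lceil\Delta_B\rceil$, and the intervals $B'$ and $I_B$;
\item for each cell $R$, the rank in $\cD_R$ of the last record made up to time $\tau_i$.
\end{itemize}
The complement of the good event forms one more type. The numbers of stages and of cells are bounded, so there are $n^{O(1)}$ types.

For a block $B$, let $\cX_B$ be the family of the $[z^i]_R$, where $i$ is a regular stage and $R$ is a cell of the falling segment of $B$ at that stage. Let $\cY_B$ be the larger family of the $[z^i]_R$ with $i$ regular and $R\subset B\cap U_i$. Both families are empty outside the good event. Let $\cX=(\cX_B)_B$.

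\head{Step 6. The entropy is carried by the falling segments.}
In this step we fix a good type and all entropies are computed for the law conditioned on it.

\begin{claim}\label{claim:tame}
If stage $i$ is tame, then $H([z^i])\leq cn/4$.
\end{claim}

\begin{proof}
Let $a\leq q$ be as in the definition and let $p_a\leq j\leq p_a+n$. Cut the differential from $p_a$ to $j$ at the marked positions. By \eqref{eq:diag} and \eqref{eq:nearmax}, the factor starting at $p_{a'}$ contributes at most $O(e^{2\zeta n})|b|^{p_{a'}-p_a}G_{a'}$ to the second column of the product. The first column has norm at most $2e^{\zeta n}$. So the product has norm $O(e^{\theta+2\zeta n})$. By (E2), (E1) and the almost periodicity of the orbit, $H([z^i])\leq4(\theta+2\zeta n)+o(n)$. Finally $4(\theta+2\zeta n)\leq0.24\,cn$.
\end{proof}

\begin{claim}\label{claim:regular}
If stage $i$ is regular, then
\[
H\big([z^i]\,\big|\,[z^{i-1}],\cX\big)\leq16\Delta^i+4\lambda mn/\eta+o(n).
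\]
\end{claim}

\begin{proof}
Extend the windows and the blocks periodically. Let $k_*$ be the first position of the window containing $p_{a_*+1}$. The marked positions in the period $[k_*-n,k_*)$ are the $p_a$ with $a_*-q<a\leq a_*$. Let $p=p_a$ be one of them. We first show that every tangent orbit at $z^i$ satisfies
\begin{equation}\label{eq:thin}
|w_j|\leq1\ \text{ on }[p,k_*)\quad\Longrightarrow\quad|w_p^\perp|\leq\Lambda^{-\eta n-1}.
\end{equation}

The stage is not tame, so there is $a'\geq a$ with $|b|^{p_{a'}-p}G_{a'}>e^\theta$. If $a'>a_*$, the same inequality holds for $a_*$, because $G_{a_*}$ is maximal and $|b|<1$. We may thus assume $a'\leq a_*$. Write $p'=p_{a'}$.

The hypothesis of \eqref{eq:thin} gives $|w_j|=O(\Lambda^{\eta n})$ on $[p,p_{a_*+1}]$. Consider a position $j\in[p',p_{a'+1}]$ at which the differential from $p'$ has norm at least $G_{a'}/2$. By \eqref{eq:nearmax}, this differential expands $v_{p'}$ by at most $2e^{\zeta n}$, which is much smaller than $G_{a'}$. So it expands the orthogonal direction by at least $G_{a'}/4$. Hence
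\[
|w_{p'}^\perp|=O\big(\Lambda^{\eta n}e^{\zeta n}/G_{a'}\big).
\]
By \eqref{eq:wronskian} and \eqref{eq:nearmax}, $|w_p^\perp|=O(\Lambda^{\eta n}e^{2\zeta n-\theta})$. Since $2\lambda\eta+2\zeta\leq3c/100<c/20$, this proves \eqref{eq:thin}.

We now reveal the orbit of $z^i$ on $[k_*-n,k_*)$, block by block, from right to left. Let $B=[k,k_+)$ be the current block. The data already revealed locate $z^i$ on $[k_+,k_*)$. We bound the conditional entropy of $[z^i]_B$ in each case, up to $o(n)$.

\head{Case A: $B$ is to the right of the marked block of its window, or this window has no marked block.}
Then $B$ is never active during the stage. By Lemma~\ref{lem:frozen}, $[z^{i-1}]$ locates $z^i$ on $B$. The cost is zero by (E1).

\head{Case B: $B$ is marked.}
The cost is at most $4\lambda mn$ by (E2). There are at most $1/\eta$ such blocks.

\head{Case C: $B$ is neutral.}
Between any two positions of $B$, in increasing order, both quantities \eqref{eq:diag} are $O(e^{2\Delta_B})$. Each one-step matrix has corner at most $\Lambda$. So the differentials from $k$ to the positions of $B$ have norm $O(ne^{4\Delta_B})$. The cost is at most $16\Delta_B$ by (E2).

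\head{Case D: $B$ is rising or falling.}
Let $p\geq k_+$ be the marked position of its window. Consider a tangent orbit with $|w_j|\leq1$ on $[k_+,k_*)$, and write $w_p=\alpha v_p+w_p^\perp$. By \eqref{eq:thin}, $|w_j-\alpha v_j|\leq1$ for all $j\in[k,p]$. Taking the position of $[k_+,p]$ where $A_j$ is largest gives $|\alpha|=O(e^{-\bar A(k_+)})$. Therefore
\[
|w_j|\leq1+O\big(e^{A_j-\bar A(k_+)}\big)\qquad(j\in B).
\]
If $B$ is rising, then $A_j\leq A_{k_+}+2\Delta_B\leq\bar A(k_+)+2\Delta_B$ on $B$. So $[k,k_*)$ is $(2\Delta_B+O(1))$-trapped by $[k_+,k_*)$, and the cost is at most $8\Delta_B$ by (E1).

If $B$ is falling, then $A_j\leq\bar A(k_+)$ on $B\setminus B'$. So $(B\setminus B')\cup[k_+,k_*)$ is $O(1)$-trapped by $[k_+,k_*)$. Moreover $\cX$ locates $z^i$ on $B'$. The cost is zero.

\medskip
The number of blocks is bounded. Adding the costs proves the claim.
\end{proof}

Let $i_0$ be the last tame stage, or $i_0=0$ if there is none. Then $H([z^{i_0}])\leq cn/4$, by Claim~\ref{claim:tame} or because $z^0\in F$. The chain rule gives
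\[
H([z^M])\leq H([z^{i_0}])+H(\cX)+\sum_{i_0<i\leq M}H\big([z^i]\,\big|\,[z^{i-1}],\cX\big).
\]
There are at most $K/\zeta$ wild stages, and each contributes at most $\omega(\delta)n+o(n)$ by (E3). Their total is at most $cn/8+o(n)$, by \eqref{eq:const2}. By Claim~\ref{claim:regular}, \eqref{eq:good} and \eqref{eq:const2}, the regular stages contribute at most
\[
0.016\,cn+KM_\nu mn+o(n)\leq cn/8 .
\]

If the type has probability at least $e^{-\sqrt n}$, then (S3) gives $H([z^M])\geq cn-o(n)$. Hence $H(\cX)\geq cn/2-o(n)$ for such a type. These good types have total probability at least $1/2$, since there are only $n^{O(1)}$ types.

From now on, $\hat H$ denotes entropy conditioned on the type and averaged over all types. We have proved
\begin{equation}\label{eq:lower}
\sum_B\hat H(\cX_B)\geq\hat H(\cX)\geq cn/4-o(n).
\end{equation}

\head{Step 7. The falling segments are trapped by their past.}

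\begin{claim}\label{claim:past}
In a regular stage, let $B'$ be a nonempty falling segment. Then $I_B\cup B'$ is $(2\Delta_B+O(1))$-trapped by $I_B$ at $z^i$.
\end{claim}

\begin{proof}
Write $I_B=[j,k)$ and consider a tangent orbit bounded by $1$ on $I_B$. Then $|w_k|\leq\Lambda$. By \eqref{eq:wronskian} and \eqref{eq:past}, $|w_k^\perp|\leq2\Lambda^{-|B'|}$. So the images of $w_k^\perp$ have norm at most $2$ on $B'$. The component of $w_k$ along $v_k$ grows by a factor $O(e^{2\Delta_B})$ on $B'$, because $\sigma_B<0$.
\end{proof}

Group the blocks according to the $m_\nu$-block containing them. For a block $B$, let $\mathcal P_B$ be the family of the pairs $(\cD_{\tilde B},\cY_{\tilde B})$, where $\tilde B$ runs over the blocks of the same group to the left of $B$. Say that $B$ is a \emph{boundary block} if it starts within $2C_1\zeta n$ of the first position of its group. The boundary blocks have total length at most $3C_1\zeta n/m_\nu+O(1)$. By \eqref{eq:const2},
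\begin{equation}\label{eq:boundary}
\sum_{B\text{ boundary}}\hat H(\cD_B)\leq cn/100+o(n).
\end{equation}

If $B$ is not a boundary block, its intervals $I_B$ lie in its group, by Claim~\ref{claim:size}. So $\mathcal P_B$ locates $z^i$ on $I_B$ at each stage concerned. Claim~\ref{claim:past}, (E1) and \eqref{eq:good} give
\begin{equation}\label{eq:inner}
\sum_{B\text{ not boundary}}\hat H(\cX_B\mid\mathcal P_B)\leq0.008\,cn+o(n).
\end{equation}

Given the type, $\cD_R$ provides the last record made in the cell $R$ up to time $\tau_i$. Since that record, the orbit has moved on $R$ by a squared distance at most $\eps|R|$. By (E3), \eqref{eq:U} and \eqref{eq:const1},
\begin{equation}\label{eq:correction}
\sum_B\hat H(\cY_B\mid\cD_B)\leq\omega(\eps)\,C_1(K+1)n+o(n)\leq cn/100+o(n).
\end{equation}

\head{Step 8. End of the proof.}
The type has entropy $O(\log n)$, so replacing $H$ by $\hat H$ changes $e(m)$ and $e(m_\nu)$ by $o(n)$. Apply the chain rule in each group. Since $\cX_B$ is a function of $\cY_B$ and of the type,
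\begin{align*}
e(m_\nu)-o(n)&\leq\sum_B\hat H(\cD_B,\cY_B\mid\mathcal P_B)\\
&\leq\sum_B\Big(\hat H(\cX_B\mid\mathcal P_B)+\hat H(\cD_B,\cY_B)-\hat H(\cX_B)\Big)\\
&\leq e(m)+\sum_B\hat H(\cX_B\mid\mathcal P_B)+\sum_B\hat H(\cY_B\mid\cD_B)-\sum_B\hat H(\cX_B).
\end{align*}
For a boundary block we use $\hat H(\cX_B\mid\mathcal P_B)\leq\hat H(\cD_B)+\hat H(\cY_B\mid\cD_B)$. We also have $e(m)\leq e(m_{\nu+1})$. Combining \eqref{eq:stable}, \eqref{eq:boundary}, \eqref{eq:inner} and \eqref{eq:correction}, we obtain
\[
\sum_B\hat H(\cX_B)\leq(0.01+0.01+0.008+0.02)\,cn+o(n).
\]
This contradicts \eqref{eq:lower} for large $n$, and proves Proposition~\ref{prop:main}.\qed

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The periodic points of $f$ lie in a compact set, and the statement only concerns periodic orbits which remain close to each other. It is therefore invariant under polynomial conjugacy. It is also invariant under replacing $f$ by $f^{-1}$, since the multiplicity of a fixed point is the intersection multiplicity of the graph with the diagonal. So we may assume that $f$ is a composition of maps \eqref{eq:henon} with $|b|<1$.

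The fixed points of $f^n$ in $B(x,n,\eps)$ are within $d_{[0,n)}$-distance $2\eps$ of one of them. By Proposition~\ref{prop:yomdin}(b), they are covered by $e^{\omega(\eps^2)n+o(n)}$ sets of $d_{[0,n)}$-diameter less than $1/n$. By Proposition~\ref{prop:main}, each of these sets contains $e^{o(n)}$ fixed points. It suffices to choose $\eps$ with $\omega(\eps^2)<\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\delta>0$ and let $\eps$ be given by Theorem~\ref{thm:B}. For large $n$, the set of real points with bounded orbit is covered by $e^{(h_{top}(f_\R)+\delta)n}$ balls $B(x,n,\eps)$. Hence $\#\Fix(f_\R^n)\leq e^{(h_{top}(f_\R)+2\delta)n}$, which gives the upper bound.

The lower bound is Katok's theorem \cite[Theorem 4.3]{Kat}: if a $C^2$ surface diffeomorphism $g$ preserves an ergodic probability $\mu$ with nonzero Lyapunov exponents, then $\limsup\frac1n\log^+\#\Fix(g^n)\geq h(g,\mu)$. The periodic orbits are produced in any given neighborhood of the support of $\mu$, so it is enough that this support be compact. On a surface, an ergodic measure of positive entropy has nonzero exponents by Ruelle's inequality. We conclude with the variational principle.
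\end{proof}

\begin{proof}[Proof of the Corollary]
Let $\mu_n$ be the uniform probability on $\Fix(f_\R^n)$, and let $\mu$ be a limit along a subsequence of the given periods. Let $\delta>0$ and let $\eps$ be given by Theorem~\ref{thm:B}. Choose a finite partition $\mathcal Q$ of the set of real points with bounded orbit, with atoms of diameter less than $\eps$ and boundaries of zero $\mu$-measure. Write $\mathcal Q^l=\bigvee_{k<l}f^{-k}\mathcal Q$.

Each atom of $\mathcal Q^n$ contains at most $e^{\delta n}$ fixed points of $f^n$. Since $\mu_n$ is invariant, for $l\leq n$ we have
\[
\frac1lH_{\mu_n}(\mathcal Q^l)\geq\frac1nH_{\mu_n}(\mathcal Q^n)\geq\frac1n\log\#\Fix(f_\R^n)-\delta .
\]
Letting $n$ and then $l$ tend to infinity gives $h(f_\R,\mu)\geq h_{top}(f_\R)-\delta$. Since $\delta$ is arbitrary, $\mu$ has maximal entropy.
\end{proof}

\end{document}
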